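\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\one{\mathbf{1}}
\def\calC{\mathcal{C}}
\def\calF{\mathcal{F}}
\def\PW{\mathrm{PW}}
\def\supp{\operatorname{supp}}
\renewcommand{\hat}{\widehat}
\renewcommand{\epsilon}{\varepsilon}

\title{The fractal uncertainty exponent is \\ doubly exponential in the porosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fractal uncertainty principle of Bourgain and Dyatlov says that the semiclassical Fourier transform, restricted to a pair of $\nu$-porous sets, has norm $O(h^\beta)$ for some $\beta>0$. The known estimates place the optimal exponent $\beta(\nu)$ between a triply exponentially small and a singly exponentially small function of $1/\nu$. We show that it is doubly exponentially small: for small $\nu$,
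$$
\exp\big(-\exp(C\nu^{-1}\log \nu^{-1})\big)\leq \beta(\nu)\leq \exp\big(-\exp(c\,\nu^{-1})\big).
$$
The lower bound also removes one exponential from the Jin--Zhang exponent for Ahlfors regular sets. Its proof replaces the Beurling--Malliavin theorem by a Lagrange interpolant with operator coefficients, assembled as a product of factors that treat near and far frequencies differently. The upper bound comes from polynomials with prescribed zeros at every scale. It also shows that a discrete Cantor set with one missing digit can have a doubly exponentially small exponent.
\end{abstract}

\medskip
\noindent
{\bf 2020 Math Subject Classification:} 42A38, 42A15, 28A80, 81Q20

\section{Introduction}

\subsection{Motivation}

For $h\in(0,1)$, the {\it semiclassical Fourier transform} is the unitary operator on $L^2(\R)$ given by
$$
\calF_h u(x):=h^{-1/2}\int_\R e^{-2\pi i xy/h}u(y)\,dy.
$$
A fractal uncertainty principle is an estimate
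\begin{equation}
\label{eq:fup}
\|\one_X\calF_h\one_Y\|_{L^2\to L^2}\leq Ch^{\beta},\qquad \beta>0,
\end{equation}
for sets $X,Y\subseteq[0,1]$ that have holes at all scales between $h$ and $1$.

\begin{definition}
A set $X\subseteq \R$ is {\it $\nu$-porous on scales $\alpha_0$ to $\alpha_1$} if every interval $I$ with $\alpha_0\leq |I|\leq\alpha_1$ contains an interval of length $\nu|I|$ that is disjoint from $X$. We let $\beta(\nu)$ be the supremum of all $\beta$ for which there is a $C$ such that \eqref{eq:fup} holds for all $h\in(0,1)$ and all measurable $X,Y\subseteq[0,1]$ that are $\nu$-porous on scales $h$ to $1$.
\end{definition}

Bourgain and Dyatlov \cite{BD} proved \eqref{eq:fup} for Ahlfors regular sets of dimension less than one, and Dyatlov and Jin \cite{DJacta} deduced that $\beta(\nu)>0$. These results give a spectral gap for every convex co-compact hyperbolic surface, and full support for semiclassical measures on compact hyperbolic surfaces. The survey \cite{Dy} describes both applications. The size of the gap is controlled by the exponent in the uncertainty principle, so one would like to know how large that exponent is.

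Jin and Zhang \cite{JZ} made the argument of \cite{BD} effective. For porous sets, their exponent has the form
\begin{equation}
\label{eq:triple}
\beta(\nu)\geq \exp\big(-\exp(\exp(\nu^{-O(1)}))\big).
\end{equation}
In the other direction, the Cantor sets of Dyatlov and Jin \cite{DJcmp} have exponents that are exponentially small in a power of $1/\nu$. We are not aware of later improvements to either form, and two levels of exponentiation separate them. This paper shows that the correct level is the middle one.

\subsection{A motivational example}
\label{sec:example}

Fix integers $M\geq2$ and $s\geq1$. For $N=M^n$, let
$$
\calC_n:=\{0\leq a<N\colon \text{the $n$ base $M$ digits of $a$ do not contain $s$ consecutive digits equal to $M-1$}\},
$$
and consider the norm of a submatrix of the discrete Fourier transform,
\begin{equation}
\label{eq:rn}
r_n:=\Big\|\big[N^{-1/2}e^{-2\pi i ab/N}\big]_{a,b\in\calC_n}\Big\|.
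\end{equation}
For $s=1$, this is a discrete Cantor set in the sense of \cite{DJcmp}. For $M=2$, it is a discrete model of a porous set with $\nu\approx 2^{-s}$.

If $n<M^s/2$, then $|\calC_n|>N/2$. By counting dimensions, some nonzero vector is supported in $\calC_n$ together with its Fourier transform, so $r_n=1$. This says nothing about the exponent, because the density of $\calC_n$ tends to zero as $n\to\infty$. We will see that the count can be carried out inside each window of about $M^s/52$ consecutive digits, and that all windows can be served by a single vector. The loss per digit is then doubly exponentially small in $M^s$.

\section{Main results}

From here on, $C$ denotes an absolute constant that may change from line to line, $\|\cdot\|$ denotes the $L^2(\R)$, $\ell^2$ or operator norm, and $\hat f(\xi):=\int f(x)e^{-2\pi i x\xi}\,dx$.

\begin{theorem}
\label{thm:main}
Let $\nu\in(0,\frac12]$ and $h\in(0,1)$. If $X,Y\subseteq[0,1]$ are measurable and $\nu$-porous on scales $h$ to $1$, then
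\begin{equation}
\label{eq:lower}
\|\one_X\calF_h\one_Y\|\leq h^\beta,\quad\text{where}\quad \beta=\exp\big(-\exp(C\nu^{-1}\log\nu^{-1})\big).
\end{equation}
On the other hand, for every $\nu\leq 2^{-14}$,
\begin{equation}
\label{eq:upper}
\beta(\nu)\leq \exp\Big(-\exp\Big(\frac1{2500\,\nu}\Big)\Big).
\end{equation}
\end{theorem}

In particular, $\log\log(1/\beta(\nu))=\nu^{-1+o(1)}$ as $\nu\to0$. The two inequalities differ by a factor of $\log\nu^{-1}$ in the inner exponent, which we do not remove.

The two sets play different roles in the proof of \eqref{eq:lower}. We use the holes of one of them, and only the covering numbers of the other.

\begin{definition}
Let $A\geq1$ and $\delta\in[0,1)$. A set $Y\subseteq\R$ satisfies the {\it $(A,\delta)$ covering criterion} if, whenever $1\leq r\leq\rho$ and $I$ is an interval of length $\rho$, the set $Y\cap I$ can be covered by at most $A(\rho/r)^\delta$ closed intervals of length $r$.
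\end{definition}

\begin{theorem}
\label{thm:general}
Let $\nu,\alpha\in(0,1]$. Suppose $X\subseteq\R$ is measurable and $\nu$-porous on scales $\alpha$ to $1$, and $Y\subseteq\R$ satisfies the $(A,\delta)$ covering criterion. If $f\in L^2(\R)$ and $\hat f$ vanishes almost everywhere outside $Y$, then
$$
\|f\|_{L^2(X)}\leq\alpha^\beta\|f\|,\quad\text{where}\quad
\beta=\exp\bigg(-\Big(\frac{CA}{\nu(1-\delta)}\Big)^{2/(1-\delta)}\bigg).
$$
\end{theorem}

This covers the original setting of \cite{BD}. A nonempty closed set $X$ is {\it $\delta$-regular with constant $C_R\geq1$ on scales $h$ to $1$} if it carries a Borel measure $\mu$ with the following properties. For every interval $I$ with $h\leq|I|\leq1$, we have $\mu(I)\leq C_R|I|^\delta$. If such an $I$ is centered at a point of $X$, then also $\mu(I)\geq C_R^{-1}|I|^\delta$.

\begin{corollary}
\label{cor:regular}
Let $\delta\in[0,1)$. If $X,Y\subseteq[0,1]$ are $\delta$-regular with constant $C_R$ on scales $h$ to $1$, then
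$$
\|\one_X\calF_h\one_Y\|\leq 2h^\beta,\quad\text{where}\quad \beta=\exp\big(-(C\,C_R)^{8/(1-\delta)^2}\big).
$$
\end{corollary}

Inequality \eqref{eq:upper} is a consequence of the following result on the example in Section \ref{sec:example}.

\begin{theorem}
\label{thm:discrete}
Let $M\geq2$ and $s\geq1$ be integers with $M^s\geq2^{11}$. There is a $c(M,s)>0$ such that, for all sufficiently large $n$ and $N=M^n$,
$$
r_n\geq c(M,s)\,N^{-\gamma},\quad\text{where}\quad\gamma=\exp\big(-M^{M^s/108}\big).
$$
\end{theorem}

\section*{Organization}

Section \ref{sec:comparison} relates these results to earlier ones. Section \ref{sec:examples} returns to the motivational example and transfers it to the real line. Section \ref{sec:strategy} sets up the polynomial method for band-limited functions and outlines both arguments. Section \ref{sec:interpolation} solves the two interpolation problems on which they rest, and Section \ref{sec:proofs} completes the proofs.

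\section{Comparison with prior art}
\label{sec:comparison}

\subsection{Comparison to effective exponents}

Under the assumptions of Corollary \ref{cor:regular} with $\delta>0$, the exponent in \cite{JZ} is
$$
\exp\Big(-\exp\Big(K\big(C_R\,\delta^{-1}(1-\delta)^{-1}\big)^{K(1-\delta)^{-2}}\Big)\Big)
$$
for an absolute constant $K$. The corollary has the same shape with the inner exponential removed.

The proofs in \cite{BD,JZ} consist of a unique continuation estimate at one scale and an iteration over scales. We keep the iteration, which is due to Bourgain and Dyatlov, and replace the first part. In those papers it is proved with a Beurling--Malliavin multiplier and a harmonic measure estimate in thin strips. That combination takes effect only at frequencies that are doubly exponentially large in $1/\nu$, whereas ours takes effect at frequency $\exp(C\nu^{-1}\log\nu^{-1})$. In both cases the exponent is exponentially small in this frequency.

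\subsection{Comparison to discrete Cantor sets}

Dyatlov and Jin \cite{DJcmp} studied Cantor sets with base $M$ and an alphabet of $M^\delta$ digits. For $\delta>\frac12$, they bounded the exponent from below using a polynomial that vanishes on the Cantor set, an argument that relies on the group structure of $\Z/M^n\Z$. They also gave alphabets whose exponent is exponentially small in a power of $M$, using vectors that are tensor products over the digits. The vectors in Theorem \ref{thm:discrete} are instead defined by conditions on long, overlapping blocks of digits, and this is the source of the second exponential.

\subsection{Other related work}

When $\delta\leq\frac12$, better exponents are available through additive energy \cite{DZ} and Dolgopyat's method \cite{DJdolg}. Higher-dimensional principles were proved by Han and Schlag \cite{HS} and Cohen \cite{Cohen}, and a version for the Dunkl transform appears in \cite{ZD}. For the conditioning of contiguous Fourier submatrices, see \cite{SU}.

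Our starting point is Li's work \cite{Li} on non-harmonic Fourier matrices. There, the smallest singular value is bounded by constructing Lagrange interpolants as products. Nodes near the target and nodes far from it are handled by different factors, and the estimate holds once the bandwidth exceeds a multiple of the local density of nodes. We apply this scheme to a spectrum made of intervals. Kovrijkine \cite{Kov} proved a Logvinenko--Sereda inequality for a spectrum made of $J$ intervals, but the logarithm of his constant is exponential in $J$, which is too large for our purpose.

\section{Examples}
\label{sec:examples}

\subsection{The motivational example revisited}

For $N=M^n$, define
$$
X_n:=\bigcup_{a\in\calC_n}\Big[\frac aN,\frac{a+\eta}N\Big],\quad\text{where}\quad\eta:=\frac1{40}.
$$

\begin{lemma}
\label{lem:transfer}
The set $X_n$ is $\frac14M^{-s-1}$-porous on scales $1/N$ to $1$, and $\|\one_{X_n}\calF_{1/N}\one_{X_n}\|\geq r_n/80$.
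\end{lemma}

\begin{proof}
Let $1/N\leq|I|\leq1$, and choose $j$ with $|I|/(2M)<M^{-j}\leq|I|/2$. Then $I$ contains a half-open $M$-adic interval of length $M^{-j}$. If $j+s\leq n$, the last $M$-adic subinterval of length $M^{-j-s}$ misses $X_n$, and its length exceeds $M^{-s-1}|I|/2$. If $j+s>n$, then $|I|<2M^s/N$. In this case $I$ contains an interval of length $1/(3N)>M^{-s}|I|/6$ that misses $N^{-1}(\Z+[0,\eta])$. This proves porosity.

Let $G$ be the matrix in \eqref{eq:rn}, and take unit vectors $u,v$ with $\langle Gv,u\rangle=r_n$. Let $\tilde u$ and $\tilde v$ be the functions equal to $\sqrt{N/\eta}\,u_a$ and $\sqrt{N/\eta}\,v_a$ on the interval of $X_n$ indexed by $a$. They have unit norm, and
$$
\langle\calF_{1/N}\tilde v,\tilde u\rangle=\frac1\eta\int_0^\eta\!\!\int_0^\eta\langle G_{x,y}v,u\rangle\,dx\,dy,
\quad\text{where}\quad G_{x,y}:=\big[N^{-1/2}e^{-2\pi i(a+x)(b+y)/N}\big]_{a,b\in\calC_n}.
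$$
The matrix $G_{x,y}$ is obtained from $G$ by multiplying by two diagonal unitary matrices and a unimodular scalar, each within $2\pi\eta$ of the identity. Hence $\|G_{x,y}-G\|\leq6\pi\eta\,r_n\leq r_n/2$, and the inner product has modulus at least $\eta r_n/2$.
\end{proof}

\subsection{Cantor sets with one missing digit}

Take $s=1$ and $M\geq2^{11}$. Lemma \ref{lem:transfer} and \eqref{eq:lower} bound $r_n$ from above, and Theorem \ref{thm:discrete} bounds it from below. For all large $n$, we obtain
$$
c(M,1)\,N^{-\exp(-\exp(M\log M/108))}\leq r_n\leq80\,N^{-\exp(-\exp(CM^2\log M))}.
$$
So the exponent of the alphabet $\{0,1,\dots,M-2\}$ is doubly exponentially small in $M$.

\section{Proof strategy}
\label{sec:strategy}

\subsection{The polynomial method}

For measurable $E\subseteq\R$, let $\PW(E)$ be the space of $f\in L^2(\R)$ such that $\hat f$ vanishes almost everywhere outside $E$. We write $D=\frac1{2\pi i}\frac d{dx}$, so that $m(D)$ is the Fourier multiplier with symbol $m$.

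\begin{definition}
For $\tau\in(0,\frac12]$, a {\it $\tau$-comb} is a set $U=\bigcup_{j\in\Z}[u_j-\tau,u_j+\tau]$ such that $[u_j-\tau,u_j+\tau]\subseteq[j,j+1]$ for each $j$. Its {\it sampling operator} is $Sf:=(f(u_j))_{j\in\Z}$.
\end{definition}

We begin with a standard fact about dense sampling.

\begin{lemma}
\label{lem:sampling}
If $I$ is a bounded interval and $f\in\PW(I)$, then $\big|\|Sf\|-\|f\|\big|\leq\pi|I|\,\|f\|$.
\end{lemma}

\begin{proof}
Modulation does not change $|f|$, so we may assume that $I$ is centered at $0$. For $x\in[j,j+1]$, we have $|f(x)-f(u_j)|\leq\|f'\|_{L^2([j,j+1])}$. Thus the step function with values $f(u_j)$ is within $\|f'\|\leq\pi|I|\,\|f\|$ of $f$ in $L^2$, and its norm is $\|Sf\|$.
\end{proof}

An {\it operator polynomial} is an expression $P(\xi)=\sum_{k=0}^dP_k\xi^k$, where the $P_k$ are bounded operators on $\ell^2(\Z)$. For $f$ with bounded spectrum, we set
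$$
P[f]:=\sum_{k=0}^dP_kSD^kf\quad\text{and}\quad|P|_R:=\sum_{k=0}^d\|P_k\|R^k.
$$
The quantity $|P|_R$ is submultiplicative. The next lemma shows that $P[f]$ is small whenever $f$ is small on the comb. It reduces lower bounds for $\|f\|_{L^2(U)}$ to the construction of polynomials.

\begin{lemma}
\label{lem:duality}
Let $U$ be a $\tau$-comb and $R\geq1/\tau$. For every $f\in\PW([-R,R])$ and every operator polynomial $P$ of degree at most $d$,
$$
\|P[f]\|\leq CR\,d!\,|P|_R\,\|f\|_{L^2(U)}^{1/4}\|f\|^{3/4}.
$$
\end{lemma}

\begin{proof}
The function $F(z):=S(f(\cdot+z))$ is entire with values in $\ell^2$. Since $R\geq2$, Lemma \ref{lem:sampling} gives $\|F(z)\|\leq7Re^{2\pi R|\operatorname{Im}z|}\|f\|$. We also have
$$
\int_{-\tau}^\tau\|F(t)\|^2\,dt=\|f\|_{L^2(U)}^2\quad\text{and}\quad\int_{-\tau}^\tau\|F'(t)\|^2\,dt\leq(2\pi R)^2\|f\|^2.
$$
Put $m:=\max_{|t|\leq\tau}\|F(t)\|$. The fundamental theorem of calculus, applied to $\|F(t)\|^2$, yields
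$$
m^2\leq\frac1{2\tau}\|f\|_{L^2(U)}^2+4\pi R\|f\|_{L^2(U)}\|f\|\leq14R\,\|f\|_{L^2(U)}\|f\|.
$$
At points with $|z|\leq\tau$, the segment $[-\tau,\tau]$ has harmonic measure at least $\frac12$ in the corresponding half-plane. Apply the two-constants theorem to $e^{\pm2\pi iRz}\langle F(z),w\rangle$ for unit vectors $w$. For $|z|=1/R$, we get $\|F(z)\|\leq e^{2\pi}(7R\|f\|)^{1/2}m^{1/2}$. By Cauchy's estimate,
$$
\|SD^kf\|=(2\pi)^{-k}\|F^{(k)}(0)\|\leq k!\,R^k\cdot CR\,\|f\|_{L^2(U)}^{1/4}\|f\|^{3/4}.
$$
Multiplying by $\|P_k\|$ and summing over $k$ finishes the proof.
\end{proof}

\subsection{Outline of the main proofs}

For Theorem \ref{thm:general}, the holes of $X$ at one scale form a comb. We cut the spectrum into short cells and look for a polynomial that detects one cell and annihilates all the others. A scalar polynomial cannot vanish on a cell, but an operator polynomial can, because the samples of a function with narrow spectrum determine that function. Each cell is removed by one quadratic factor. On nearby cells this factor acts exactly as a scalar multiplier. On far cells it distorts the sampling operator, by amounts that are summable.

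The degree is therefore proportional to the number of cells. An interval of length $2R$ meets $Y$ in $O(R^\delta)$ cells, so we lose a factor $\exp(O(R^\delta\log R))$. A convolution kernel that fits inside the holes damps frequencies beyond $R$ by $\exp(-c\nu R)$, and this outweighs the loss once $R$ is large.

For Theorem \ref{thm:discrete}, we require that in each block of $k$ consecutive digits, the vector is the coefficient sequence of a polynomial with a high-order zero in a forbidden arc. These linear conditions have small relative rank, and each overlaps with $O(k)$ others. An induction in the manner of the Lov\'asz local lemma \cite{EL}, and of its version for subspaces \cite{AKS}, shows that they have a common solution.

\section{Two interpolation problems}
\label{sec:interpolation}

\subsection{Lagrange interpolants with operator coefficients}

Fix a comb with sampling operator $S$. Set $p:=40$ and $b:=1/1296$. For $l\in\Z$, define the {\it cell} $Q_l$, its center $y_l$, and the {\it window} $W_l$ by
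$$
Q_l:=[lb,(l+1)b),\qquad y_l:=(l+\tfrac12)b,\qquad W_l:=\bigcup_{|l'-l|\leq p}Q_{l'}.
$$
Each window has length $\frac1{16}$, so Lemma \ref{lem:sampling} gives
\begin{equation}
\label{eq:window}
0.8\,\|f\|\leq\|Sf\|\leq1.2\,\|f\|\quad\text{for all }f\in\PW(W_l).
\end{equation}
The construction below removes one cell at a time. It resembles the factorization of a matrix polynomial into prescribed divisors \cite{GLR}, with the added need to keep all operators well conditioned.

\begin{proposition}
\label{prop:lagrange}
Let $R\geq2$, and let $Q_{l_0},\dots,Q_{l_{\ell-1}}$ be distinct cells that meet $[-R,R]$, with union $E$. There is an operator polynomial $P$ of degree at most $2\ell$ such that $|P|_R\leq(CR)^{2\ell}$ and
$$
\|P[f]\|\geq4^{-\ell}\,\|\one_{Q_{l_0}}(D)f\|\quad\text{for all }f\in\PW(E).
$$
\end{proposition}

\begin{proof}
Let $E_i:=E\setminus(Q_{l_1}\cup\dots\cup Q_{l_i})$, so that $E_0=E$ and $E_{\ell-1}=Q_{l_0}$. For $1\leq i<\ell$, define
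$$
q_i(\xi):=\Big(\frac{\xi-y_{l_i}}b\Big)^2\quad\text{and}\quad w_i:=\frac{\one_{\R\setminus W_{l_i}}}{q_i}.
$$
We have $q_i\leq\frac14$ on $Q_{l_i}$ and $q_i\geq\frac14$ elsewhere. For any $l$, the supremum of $w_i$ on $W_l$ is at most $(p+\frac12)^{-2}$. It is also at most $(|l-l_i|-p-\frac12)^{-2}$ if $|l-l_i|>2p$. Since the $l_i$ are distinct,
\begin{equation}
\label{eq:summable}
\sum_i\sup_{W_l}w_i\leq\frac{4p+1}{(p+\frac12)^2}+2\sum_{j>p}\frac1{(j-\frac12)^2}\leq\frac6p.
\end{equation}

We construct bounded operators $S_i\colon\PW(E_i)\to\ell^2$, starting from $S_0:=S$, such that for every $l\in\Z$,
\begin{equation}
\label{eq:induction}
\|S_if-Sf\|\leq2\Big(\sum_{j\leq i}\sup_{W_l}w_j\Big)\|f\|\quad\text{for all }f\in\PW(W_l\cap E_i).
\end{equation}
By \eqref{eq:summable}, the right side is at most $0.3\|f\|$. Together with \eqref{eq:window}, this implies
\begin{equation}
\label{eq:stable}
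\tfrac12\|f\|\leq\|S_if\|\leq\tfrac32\|f\|\quad\text{for all }f\in\PW(W_l\cap E_i).
\end{equation}

Suppose $S_{i-1}$ has been constructed. By \eqref{eq:stable}, it maps $\PW(W_{l_i}\cap E_{i-1})$ isomorphically onto a closed subspace of $\ell^2$. Define $T_i$ on this subspace by
$$
T_iS_{i-1}f:=S_{i-1}(q_i\one_{Q_{l_i}})(D)f\quad\text{for }f\in\PW(W_{l_i}\cap E_{i-1}),
$$
and let $T_i$ vanish on the orthogonal complement. Then $\|T_i\|\leq\frac32\cdot\frac14\cdot2<1$. On $\PW(E_i)$, set
$$
S_i:=S_{i-1}-T_iS_{i-1}w_i(D).
$$
Fourier multipliers preserve $\PW(W_l\cap E_i)$. For $f$ in this space, \eqref{eq:stable} at step $i-1$ shows that $\|S_if-S_{i-1}f\|\leq\frac32(\sup_{W_l}w_i)\|f\|$. This proves \eqref{eq:induction} at step $i$.

These operators satisfy
\begin{equation}
\label{eq:factor}
S_{i-1}q_i(D)f-T_iS_{i-1}f=S_i(q_i\one_{E_i})(D)f\quad\text{for all }f\in\PW(E_{i-1}).
\end{equation}
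By linearity, there are two cases to check. If the spectrum of $f$ lies in $W_{l_i}$, the left side equals $S_{i-1}(q_i\one_{E_i})(D)f$ by the definition of $T_i$. So does the right side, since $w_i$ vanishes on $W_{l_i}$. If the spectrum lies outside $W_{l_i}$, then $f\in\PW(E_i)$ and $w_i(D)q_i(D)f=f$, so \eqref{eq:factor} follows from the definition of $S_i$.

Now let $P^{(0)}$ be the identity, and put
$$
P^{(i)}(\xi):=(q_i(\xi)-T_i)P^{(i-1)}(\xi)\quad\text{and}\quad m_i:=q_1\cdots q_i\one_{E_i}.
$$
Then $P^{(i)}[f]=P^{(i-1)}[q_i(D)f]-T_iP^{(i-1)}[f]$. By \eqref{eq:factor} and induction, $P^{(i)}[f]=S_im_i(D)f$ for all $f\in\PW(E)$.

We take $P:=P^{(\ell-1)}$. The symbol $m_{\ell-1}$ vanishes outside $Q_{l_0}$ and is at least $4^{1-\ell}$ on it, so \eqref{eq:stable} gives the lower bound for $\|P[f]\|$. Finally, $|y_{l_i}|\leq2R$ implies $|q_i-T_i|_R\leq(3R/b)^2+1$, which gives the bound for $|P|_R$.
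\end{proof}

\begin{proposition}
\label{prop:bands}
There is an absolute constant $C_0\geq1$ with the following property. Let $U$ be a $\tau$-comb and $R\geq1/\tau$. If $E\subseteq[-R,R]$ can be covered by $J\geq1$ intervals of length $1$, then $\|f\|\leq R^{C_0J}\|f\|_{L^2(U)}$ for all $f\in\PW(E)$.
\end{proposition}

\begin{proof}
The number $\ell$ of cells that meet $E$ satisfies $\ell\leq CJ$ and $\ell\leq CR$. In particular, $(2\ell)!\leq(CR)^{2\ell}$. For each of these cells $Q$, Proposition \ref{prop:lagrange} and Lemma \ref{lem:duality} give
$$
\|\one_Q(D)f\|\leq R^{C\ell}\,\|f\|_{L^2(U)}^{1/4}\|f\|^{3/4},
$$
where we used $R\geq2$ to absorb constants. Sum over the $\ell$ cells, divide by $\|f\|^{3/4}$, and take fourth powers.
\end{proof}

The next step allows an unbounded spectrum, provided that its density at one scale is small compared to $\tau$.

\begin{proposition}
\label{prop:onescale}
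Let $C_1:=C_0+5$, let $U$ be a $2\tau$-comb, and let $R\geq2$ and $J\geq1$ satisfy
$$
C_1J\log R\leq\tau R.
$$
Suppose $Y\subseteq\R$ is measurable, and its intersection with any interval of length $2R$ can be covered by $J$ intervals of length $1$. Then $\|g\|\leq e^R\|g\|_{L^2(U)}$ for all $g\in\PW(Y)$.
\end{proposition}

\begin{proof}
The assumption implies $R\geq1/\tau$. Let $U'$ be the $\tau$-comb with the same centers as $U$, and put $K:=R^{C_0J}$ and $q:=\lfloor\tau R\rfloor$. Let $\psi$ be the $q$-fold convolution of the uniform probability density on $[-\tau/q,\tau/q]$. It is supported in $[-\tau,\tau]$ and has integral one, so $\|\psi\|\geq1$. Also, $|\hat\psi(\xi)|\leq(R/(2\pi|\xi|))^q$, and hence
$$
\int_{|\xi|>R}|\hat\psi(\xi)|^2\,d\xi\leq2R\,(2\pi)^{-2q}.
$$

For $\zeta\in\R$, let $g_\zeta:=\hat\psi(D-\zeta)g$. Let $g_\zeta^{\rm far}$ be the part of $g_\zeta$ with spectrum outside $[\zeta-R,\zeta+R]$. After a modulation, Proposition \ref{prop:bands} applies to $g_\zeta-g_\zeta^{\rm far}$ and the comb $U'$. It gives
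\begin{equation}
\label{eq:split}
\|g_\zeta\|\leq K\|g_\zeta\|_{L^2(U')}+2K\|g_\zeta^{\rm far}\|.
\end{equation}
The multiplier $\hat\psi(D-\zeta)$ is convolution with a function supported in $[-\tau,\tau]$. Therefore $g_\zeta=\hat\psi(D-\zeta)(\one_Ug)$ on $U'$. By Plancherel's theorem,
$$
\int_\R\|g_\zeta\|^2\,d\zeta=\|\psi\|^2\|g\|^2,\qquad
\int_\R\|g_\zeta\|_{L^2(U')}^2\,d\zeta\leq\|\psi\|^2\|g\|_{L^2(U)}^2,
$$
and $\int_\R\|g_\zeta^{\rm far}\|^2\,d\zeta\leq2R\,(2\pi)^{-2q}\|g\|^2$. Taking the $L^2(d\zeta)$ norm of \eqref{eq:split} and dividing by $\|\psi\|$, we obtain
$$
\|g\|\leq K\|g\|_{L^2(U)}+2K\sqrt{2R}\,(2\pi)^{-q}\|g\|.
$$
Since $q\geq(C_0J+3)\log R$, we have $(2\pi)^q\geq R^3K\geq4K\sqrt{2R}$. The last term is thus at most $\frac12\|g\|$. We conclude by noting that $2K\leq R^{C_1J}\leq e^R$.
\end{proof}

\subsection{Polynomials with zeros at every scale}
\label{sec:zeros}

The following elementary form of the local lemma will be used twice, once for dimensions and once for probabilities.

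\begin{lemma}
\label{lem:local}
Let $k\geq1$ be an integer and $0\leq\theta\leq1/(4k)$. Suppose $x_j=1$ for $j\leq0$, and $x_{j+1}\geq x_j-\theta x_{j+1-k}$ for $0\leq j<n$. Then $x_n\geq(1-2\theta)^n$.
\end{lemma}

\begin{proof}
We show by induction that $x_{j+1}\geq(1-2\theta)x_j>0$. This is trivial for $j<0$. If it holds for all indices below $j$, then $x_j\geq(1-2\theta)^{k-1}x_{j+1-k}\geq\frac12x_{j+1-k}>0$. The assumption now gives the claim at index $j$.
\end{proof}

For the rest of this subsection, assume that $M^s\geq2^{11}$, and set
$$
\mu:=M^{-s},\qquad k:=\lfloor M^s/52\rfloor,\qquad\Lambda:=M^k.
$$
Since $s\leq\log_2(M^s)$, we have $k\geq2s$. We also have $k\geq M^s/54$. For $u\in\C^\Lambda$, write $\check u(\varphi):=\sum_{a=0}^{\Lambda-1}u_ae^{-2\pi ia\varphi}$. Let $W\subseteq\C^\Lambda$ be the subspace of all $u$ such that $\check u$ vanishes to order at least $m:=12\mu\Lambda$ at the point $1-\mu/2$. Its codimension is at most $m$.

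\begin{lemma}
\label{lem:arc}
If $u\in W$ and $\varphi\in[1-\mu,1]$, then $|\check u(\varphi)|^2\leq\epsilon\|u\|^2$, where $\epsilon:=e^{-22\sqrt\Lambda}$.
\end{lemma}

\begin{proof}
The function $e^{\pi i(\Lambda-1)\varphi}\check u(\varphi)$ also vanishes to order $m$ at $1-\mu/2$. Its $m$-th derivative is bounded by $(\pi\Lambda)^m\sqrt\Lambda\,\|u\|$. By Taylor's formula and $m!\geq(m/e)^m$,
$$
|\check u(\varphi)|\leq\sqrt\Lambda\,\Big(\frac{e\pi\mu\Lambda}{2m}\Big)^m\|u\|=\sqrt\Lambda\,\Big(\frac{e\pi}{24}\Big)^m\|u\|\leq\sqrt\Lambda\,e^{-m}\|u\|.
$$
It remains to use $\mu\Lambda\geq\sqrt\Lambda$ and $\Lambda\leq e^{2\sqrt\Lambda}$.
\end{proof}

We call $v\in\C^{M^n}$ {\it admissible} if it satisfies two conditions.
\begin{enumerate}
\item[(a)] It is supported in $\calC_n$.
\item[(b)] Whenever $0\leq t\leq n-k$, $0\leq a'<M^t$ and $0\leq a''<M^{n-t-k}$, the vector $(v_{a'+M^ta+M^{t+k}a''})_{0\leq a<\Lambda}$ belongs to $W$.
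\end{enumerate}

\begin{proposition}
\label{prop:admissible}
For every $n$, there is a nonzero admissible vector in $\C^{M^n}$.
\end{proposition}

\begin{proof}
Let $V_j$ be the space of admissible vectors in $\C^{M^j}$, with $V_0=\C$, and put $x_j:=M^{-j}\dim V_j$. For $j<0$, put $x_j:=1$. We identify $\C^{M^{j+1}}$ with $\C^{M^j}\otimes\C^M$, where the last factor corresponds to the leading digit. Then $V_{j+1}\subseteq V_j\otimes\C^M$, so the sequence $x_j$ is nonincreasing.

Inside $V_j\otimes\C^M$, the space $V_{j+1}$ is cut out by the conditions that involve the leading digit. There are at most two kinds.

The first is (b) for the leading $k$ digits, which is present when $j+1\geq k$. We have $V_j\otimes\C^M\subseteq V_{j+1-k}\otimes\C^\Lambda$. In the larger space, this condition defines the subspace $V_{j+1-k}\otimes W$. Hence it lowers the dimension by at most $m\dim V_{j+1-k}$.

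The second is that $v$ vanishes when the leading $s$ digits all equal $M-1$, which is present when $j+1\geq s$. By the same reasoning, it lowers the dimension by at most $\dim V_{j+1-s}$.

Dividing by $M^{j+1}$, we find that
$$
x_{j+1}\geq x_j-12\mu\,x_{j+1-k}-\mu\,x_{j+1-s}\geq x_j-13\mu\,x_{j+1-k}.
$$
Since $52\mu k\leq1$, Lemma \ref{lem:local} shows that $x_n>0$.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:general}}

\begin{proof}
We follow the iteration of \cite{BD}. Define
$$
\tau:=\frac\nu8,\qquad R:=\Big(\frac{320\,C_1A}{\nu(1-\delta)}\Big)^{2/(1-\delta)},\qquad J:=\lfloor20AR^\delta\rfloor,\qquad\theta:=\frac{e^{-2R}}8,\qquad L:=\frac2{\nu\theta}.
$$
The inequality $\log R\leq\frac2{1-\delta}R^{(1-\delta)/2}$ shows that $C_1J\log R\leq\tau R$.

Let $k_0:=\lfloor\log(1/\alpha)/\log L\rfloor$. We construct $f_0:=f,f_1,\dots,f_{k_0+1}$ such that $\supp\hat f_k\subseteq Y+[-2L^k,2L^k]$ and
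\begin{equation}
\label{eq:step}
\|f_{k+1}\|\leq(1-2\theta)\|f_k\|,\qquad|f_{k+1}|\geq(1-\theta)|f_k|\ \text{ on }X.
\end{equation}
The condition on the spectrum holds for $f_0$. Suppose $f_k$ is given with $k\leq k_0$, and put $r:=L^k$. Since $\alpha\leq1/r\leq1$, each interval $[j,j+1]$ contains an interval of length $\nu$ that misses $rX$. Let $u_j$ be its center. Let $U$ and $U^+$ be the $\frac\nu4$-comb and the $\frac{3\nu}8$-comb with these centers.

The function $g(x):=f_k(x/r)$ has spectrum in $Y/r+[-2,2]$. By the covering criterion, the part of $Y/r$ in an interval of length $2R+4\leq4R$ is covered by at most $4AR^\delta$ unit intervals. Hence the part of $\supp\hat g$ in an interval of length $2R$ is covered by $J$ unit intervals. Proposition \ref{prop:onescale} gives
$$
\|g\|_{L^2(U)}^2\geq e^{-2R}\|g\|^2=8\theta\|g\|^2.
$$

Let $\phi(x):=\sin^2(\pi Lx)/(\pi^2Lx^2)$ be the Fej\'er kernel. It is a probability density with spectrum in $[-L,L]$, and its mass outside $[-\frac\nu8,\frac\nu8]$ is at most $16/(\pi^2L\nu)\leq\theta$. Consequently, the function $\Psi:=1-\phi*\one_{U^+}$ satisfies
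$$
0\leq\Psi\leq1,\qquad\Psi\leq\theta\ \text{ on }U,\qquad\Psi\geq1-\theta\ \text{ on }rX.
$$
Set $f_{k+1}(x):=\Psi(rx)f_k(x)$. The spectrum grows by at most $L^{k+1}$ on each side, so $\supp\hat f_{k+1}\subseteq Y+[-2L^{k+1},2L^{k+1}]$. Moreover,
$$
\|\Psi g\|^2\leq\|g\|^2-\tfrac12\|g\|_{L^2(U)}^2\leq(1-4\theta)\|g\|^2.
$$
This proves \eqref{eq:step}.

Iterating \eqref{eq:step} and using $1-2\theta\leq(1-\theta)^2$, we obtain
$$
\|f\|_{L^2(X)}\leq(1-\theta)^{k_0+1}\|f\|\leq\alpha^{\theta/\log L}\|f\|.
$$
Finally, $\log L=2R+\log(16/\nu)\leq3R$, so $\theta/\log L\geq e^{-3R}$. The theorem follows with $C=640\,C_1$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:regular}}

\begin{proof}
Let $Z$ be either $X$ or $Y$, let $h\leq r\leq\rho$, and let $I$ be an interval of length $\rho$. We claim that $Z\cap I$ is covered by at most $A(\rho/r)^\delta$ intervals of length $r$, where $A:=4C_R^2$. This is trivial if $r\geq1$, so assume $r<1$.

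Choose a maximal subset of $Z\cap I$ whose points are more than $r$ apart. The intervals of length $r$ centered at these points are disjoint, and they lie in the union of two intervals of length $\min\{\rho,1\}$. Comparing measures shows that there are at most $2C_R^2(\rho/r)^\delta$ points. Their $r$-neighborhoods cover $Z\cap I$, which proves the claim. In particular, $-Y/h$ satisfies the $(A,\delta)$ covering criterion.

Let $T:=\lfloor(3A)^{1/(1-\delta)}\rfloor+1$. Divide an interval of length between $Th$ and $1$ into $T$ equal pieces. By the claim, at most $3AT^\delta<T$ pieces meet $X$. Thus $X$ is $\frac1T$-porous on scales $Th$ to $1$.

For $u\in L^2$, the function $\calF_h\one_Yu$ belongs to $\PW(-Y/h)$. Theorem \ref{thm:general} gives $\|\one_X\calF_h\one_Y\|\leq(Th)^{\beta'}$, where
$$
\beta':=\exp\big(-(CAT/(1-\delta))^{2/(1-\delta)}\big).
$$
This bound is trivially true if $Th>1$. Since $\beta'\leq e^{-T}$, we have $T^{\beta'}\leq2$. Using $T\leq2(12C_R^2)^{1/(1-\delta)}$ and $1/(1-\delta)\leq2^{1/(1-\delta)}$, we see that $\beta'\geq\exp(-(C\,C_R)^{8/(1-\delta)^2})$.
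\end{proof}

\subsection{Proof of Theorem \ref{thm:discrete}}

\begin{proof}
We use the notation of Section \ref{sec:zeros} and assume $n\geq k$. By Proposition \ref{prop:admissible}, there is an admissible unit vector $v\in\C^N$. Let $\xi$ be a random element of $\{0,1,\dots,N-1\}$ with distribution $|\hat v(\xi)|^2$, where
$$
\hat v(\xi):=N^{-1/2}\sum_av_ae^{-2\pi ia\xi/N}.
$$
Write $\xi=\sum_j\xi_jM^j$. For $k\leq i\leq n$, let $B_i$ be the event that $\xi_{i-s}=\dots=\xi_{i-1}=M-1$. Equivalently, the fractional part of $\xi/M^i$ lies in $[1-\mu,1)$. We claim that
\begin{equation}
\label{eq:conditional}
\mathbb{P}\big(B_i\text{ and }\xi\equiv\rho\!\!\pmod{M^{i-k}}\big)\leq\epsilon\,\mathbb{P}\big(\xi\equiv\rho\!\!\pmod{M^{i-k}}\big)
\quad\text{for all }0\leq\rho<M^{i-k}.
\end{equation}

To prove this, put $t:=n-i$. For $0\leq a'<M^t$, define $u^{a'}\in\C^\Lambda$ by
$$
u^{a'}_a:=\sum_{0\leq a''<M^{i-k}}v_{a'+M^ta+M^{t+k}a''}\,e^{-2\pi ia''\rho/M^{i-k}}.
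$$
By (b), each $u^{a'}$ belongs to $W$. Write $\xi=\rho+M^{i-k}y+M^iz$ with $0\leq y<\Lambda$ and $0\leq z<M^t$, and let $\varphi_y:=(\rho+M^{i-k}y)/M^i$. Then
$$
\hat v(\xi)=N^{-1/2}\sum_{a'}e^{-2\pi ia'(\varphi_y+z)/M^t}\,\check u^{a'}(\varphi_y).
$$
By Parseval's identity in $z$, the pair $(\rho,y)$ has probability $M^{-i}\sum_{a'}|\check u^{a'}(\varphi_y)|^2$. The points $\varphi_y$ are equally spaced with spacing $1/\Lambda$, so the sum of these probabilities over all $y$ equals $M^{-i}\Lambda\sum_{a'}\|u^{a'}\|^2$. The event $B_i$ occurs exactly when $\varphi_y\in[1-\mu,1)$. By Lemma \ref{lem:arc}, the sum over such $y$ is at most $\epsilon M^{-i}\Lambda\sum_{a'}\|u^{a'}\|^2$. This proves \eqref{eq:conditional}.

Let $x_j$ be the probability that no $B_i$ with $k\leq i\leq j$ occurs, so that $x_j=1$ for $j<k$. The events $B_i$ with $i\leq j+1-k$ are determined by $\xi$ modulo $M^{j+1-k}$. Hence \eqref{eq:conditional} implies $x_{j+1}\geq x_j-\epsilon x_{j+1-k}$. Since $4\epsilon k\leq1$, Lemma \ref{lem:local} gives $x_n\geq(1-2\epsilon)^n$.

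By the pigeonhole principle, there is a $0\leq\rho_0<\Lambda$ such that, with probability at least $x_n/\Lambda$, no $B_i$ occurs and $\xi\equiv\rho_0\pmod\Lambda$. On this event $\xi-\rho_0\in\calC_n$, because its lowest $k$ digits are zero and its other digits contain no forbidden run. The unit vector $(v_ae^{-2\pi ia\rho_0/N})_a$ is supported in $\calC_n$, and its Fourier transform is $\hat v(\cdot+\rho_0)$. Therefore
$$
r_n\geq\Lambda^{-1/2}(1-2\epsilon)^{n/2}\geq\Lambda^{-1/2}e^{-2\epsilon n}\geq\Lambda^{-1/2}N^{-3\epsilon}.
$$
To finish, note that $3\epsilon\leq e^{-\sqrt\Lambda}$ and $\sqrt\Lambda=M^{k/2}\geq M^{M^s/108}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We need the fact that a $\nu$-porous set has dimension at most $1-c\nu$. This is known in much greater generality \cite{JJKRRS}, and we include a short proof of the form we use.

\begin{lemma}
\label{lem:porous}
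If $Y$ is contained in an interval of length $N$ and is $\nu$-porous on scales $1$ to $N$, where $\nu\leq1$, then $Y$ satisfies the $(3,1-\frac\nu2)$ covering criterion.
\end{lemma}

\begin{proof}
Let $1\leq r\leq\rho$ and $|I|=\rho$. Let $E$ be the closure of $Y\cap I$, which we may assume is nonempty. For $t\geq1$, let $m(t)$ be the measure of $E+[-t,t]$, and let $c(t)$ be its number of connected components. The function $m$ is Lipschitz, and $m'(t)=2c(t)$ almost everywhere.

Each component has the form $[x-t,x'+t]$, where $x,x'\in E$ and every open subinterval of $[x,x']$ longer than $2t$ meets $E$. If $x'-x\geq1$, then porosity forces $\nu(x'-x)\leq2t$. In either case, the component has length at most $4t/\nu$. Hence $m(t)\leq(2t/\nu)\,m'(t)$, and integration gives
$$
m(r)\leq(r/\rho)^{\nu/2}m(\rho)\leq3\rho\,(r/\rho)^{\nu/2}.
$$
Every interval $[jr,(j+1)r]$ that meets $E$ lies in $E+[-r,r]$, so there are at most $m(r)/r$ such intervals.
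\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:porous}, the set $-Y/h$ satisfies the $(3,1-\frac\nu2)$ covering criterion. Apply Theorem \ref{thm:general} with $\alpha=h$ to $f=\calF_h\one_Yu\in\PW(-Y/h)$. The resulting exponent is $\exp(-(6C/\nu^2)^{4/\nu})$, which proves \eqref{eq:lower}.

Now suppose $\nu\leq2^{-14}$. Take $M=2$, and let $s$ be the largest integer with $2^{-s-3}\geq\nu$. Then $s\geq11$ and $2^s>1/(16\nu)$. Put $h=2^{-n}$. By Lemma \ref{lem:transfer}, the set $X_n$ is $\nu$-porous on scales $h$ to $1$. The same lemma and Theorem \ref{thm:discrete} show that, for all large $n$,
$$
\|\one_{X_n}\calF_h\one_{X_n}\|\geq\frac{c(2,s)}{80}\,h^\gamma,\quad\text{where}\quad\gamma=\exp\big(-2^{2^s/108}\big).
$$
Letting $n\to\infty$ gives $\beta(\nu)\leq\gamma$. Since $(\log2)/1728>1/2500$, this proves \eqref{eq:upper}.
\end{proof}

\section*{Conclusion and future work}

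The optimal exponent in the one-dimensional fractal uncertainty principle is doubly exponentially small in the porosity. Both halves of the proof compare the same two quantities: the number of frequencies available at a given scale, and the number of conditions that a hole imposes. When there are more frequencies than conditions, a function can hide from the holes. When there are substantially fewer, a Lagrange interpolant detects it.

The factor $\log\nu^{-1}$ in \eqref{eq:lower} appears because Proposition \ref{prop:onescale} uses only the holes at a single scale. These have density of order $\nu$, so we must wait until the density of the spectrum falls below a power of $\nu$. We expect that $\log\log(1/\beta(\nu))$ is comparable to $1/\nu$, and a proof would probably have to use holes at many scales together.

We have not optimized any constants, and we have not carried the new exponent through the applications to hyperbolic surfaces. It would also be interesting to know whether interpolants with operator coefficients can replace the multiplier constructions of \cite{HS,Cohen} in higher dimensions.

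\end{document}
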